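\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\co{\colon\thinspace}
\def\ep{\epsilon}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\En{\mathcal{E}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title[Hofer rigidity of coisotropic submanifolds]{Hofer rigidity of coisotropic submanifolds without stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact coisotropic submanifold of a geometrically bounded symplectic manifold has positive displacement energy, and that the Hofer distance on its Hamiltonian orbit is nondegenerate, whenever its characteristic foliation is framed by commuting vector fields or has negatively curved leaves. This confirms conjectures of Ginzburg and Usher for all stable coisotropic submanifolds, for all regular level sets of Poisson commuting functions, and for all orientable coisotropic submanifolds of codimension two without parabolic leaves. The proof replaces the Lagrangian boundary condition for pseudoholomorphic discs by a coupling to leafwise harmonic discs.
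\end{abstract}

\maketitle

This paper extends Chekanov's rigidity theorems for Lagrangian submanifolds to a large class of coisotropic submanifolds, singled out by a curvature condition. The first section proves an a priori estimate (Theorem \ref{fill}) for discs in a presymplectic manifold that are holomorphic across the null foliation and harmonic along it. In the second section these discs serve as a boundary condition for pseudoholomorphic discs, and the resulting moduli spaces are shown to be compact at low energy (Proposition \ref{compact}). The third section deduces the main result, an energy-capacity inequality (Theorem \ref{main}) which implies that the Hofer distance on the orbit of the submanifold is nondegenerate (Corollary \ref{nondeg}). It applies to stable submanifolds and to level sets of commuting functions (Corollary \ref{list}), in codimension two when there is no parabolic leaf (Corollary \ref{two}), and to many divisors in holomorphic symplectic manifolds (Corollary \ref{divisor}).

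\section{Filling loops in a presymplectic manifold}

Let $(M,\omega)$ be a geometrically bounded symplectic manifold, and let $\|\cdot\|$ be the Hofer norm on its group $Ham(M,\omega)$ of compactly supported Hamiltonian diffeomorphisms. Chekanov proved that a compact Lagrangian submanifold $C\subset M$ has positive displacement energy \cite{Ch98}, and that the pseudometric
\[ \delta(C_0,C_1)=\inf\{\|\phi\| \mid \phi(C_0)=C_1\} \]
on the orbit $\mathcal{L}(C)$ of $C$ under $Ham(M,\omega)$ is nondegenerate \cite{Ch00}. Ginzburg conjectured that the first statement holds for every compact coisotropic submanifold \cite[Question 1.1]{Gi}, and Usher conjectured the same for the second \cite[Conjecture 1.2]{U14}. No other submanifolds are candidates for the second statement: by \cite{U14}, or by \cite[Corollary 2.3]{U15}, nondegeneracy of $\delta$ forces $C$ to be coisotropic. Coisotropic submanifolds are known to be rigid in a local sense \cite{HLS}, \cite{U22}, but this says nothing about Hamiltonians of large support.

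The global statements are known for hypersurfaces, and when a dense subset of $C$ is covered by compact Lagrangian submanifolds contained in $C$ \cite{U14}. The latter includes the \emph{regular} case, in which the characteristic foliation is a fibration (see also \cite{Zi}). Most other work assumes that $C$ is \emph{stable} in the sense of \cite{Bo}, \cite{Gi}: there are one-forms $\alpha_1,\dots,\alpha_k$ on $C$ which restrict to a coframe of $TC^{\omega}$ and satisfy $TC^\omega\subset\ker d\alpha_i$. Positivity of the displacement energy of stable submanifolds is proved in \cite{Gi}, \cite{Ke} and \cite{U11}, always under a topological hypothesis such as the discreteness of $\omega(\pi_2(C))$; the last paper also treats certain totally geodesic foliations. Nondegeneracy of $\delta$ is obtained for stable $C$ in \cite[Theorem 1.4]{U14} when, in addition to this discreteness, $M$ is compact and every leaf is dense. Stability is restrictive. For instance, a regular level set of commuting functions need not be stable.

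We will prove both statements, with no assumption on the topology of $M$ or the density of leaves, whenever $TC^\omega$ is framed by commuting vector fields or the leaves are negatively curved. Both are instances of a condition (Definitions \ref{nonpos} and \ref{type}) that also covers the Lagrangian and regular cases. We do not settle either conjecture for arbitrary $C$.

Requiring a pseudoholomorphic disc to have boundary on $C$ is neither an elliptic condition nor one that controls area. We repair both defects by asking that the boundary loop also bound a second disc, which is antiholomorphic across the leaves and harmonic along them. For one-dimensional leaves the second disc solves essentially the equation of \cite{Ho}, and von Bergmann \cite{vB} used maps of this kind to join holomorphic curves across a fold. The difficulty is that symplectic area does not see motion along the leaves, and without stability this motion is hard to control (compare \cite{FH}). The new ingredient, proved in this section, is that for a disc of small transverse energy the motion along the leaves is bounded linearly in terms of the boundary loop, however long that loop may be.

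We now fix notation. A \emph{presymplectic manifold} $(Q,\sigma)$ will mean a compact manifold without boundary, with a closed two-form of constant rank $2m$. The bundle $E=\ker\sigma$ is tangent to a foliation. Given a complement $\xi$ to $E$ in $TQ$, we write $p=p^E+p^\xi$ for $p\in TQ$. Curvature is defined by $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$.

\begin{dfn}\label{nonpos}
$(Q,\sigma)$ is \textbf{nonpositive} if there are a Riemannian metric on $Q$, a metric connection $\nabla$ on $E$ restricting to the Levi-Civita connection of each leaf, and a constant $\Lambda$ such that, with $\xi=E^\perp$,
\begin{equation}\label{curv}
\langle R(p_1,p_2)p_2^E,p_1^E\rangle\leq\Lambda\,\big(|p_1|^2+|p_2|^2\big)\big(|p_1^\xi|^2+|p_2^\xi|^2\big)
\end{equation}
for all $y\in Q$ and $p_1,p_2\in T_yQ$.
\end{dfn}

Thus the leaves have nonpositive curvature, and the components of $R$ with one leafwise and one transverse argument are dominated by that curvature. Proposition \ref{examples} gives examples.

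For the rest of the section fix such data. The metric on $\xi$ affects only $\Lambda$, so we may take it to be $\sigma(\cdot,I\cdot)$ for a compatible complex structure $I$ on $\xi$. Choose a Hermitian connection on $\xi$, and write $\nabla$ also for the direct sum connection on $TQ$. Its torsion $T$ vanishes on $E\times E$, so
\begin{equation}\label{torsion}
|T(p_1,p_2)|\leq c\,\big(|p_1||p_2^\xi|+|p_1^\xi||p_2|\big).
\end{equation}
Here and below $c$ is a constant which depends only on the fixed geometric data and may change from line to line.

Let $D\subset\C$ be the closed unit disc, with coordinate $z=s+it$. Subscripts $s,t$ on maps denote partial derivatives, and $|dv|^2=|v_s|^2+|v_t|^2$. A \emph{filling} is a smooth map $v\co D\to Q$ satisfying the conformally invariant equations
\begin{equation}\label{veq}
v_s^\xi-Iv_t^\xi=0,\qquad \nabla_sv_s^E+\nabla_tv_t^E=0.
\end{equation}

We begin with a perturbed form of Carleman's isoperimetric inequality. Its proof combines that inequality with the familiar arguments behind the estimates of Trudinger \cite{Tr} and Brezis--Merle \cite{BM}.

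\begin{lemma}\label{carleman}
Let $f>0$ and $V\geq0$ be smooth functions on $D$ and let $\beta$ be a smooth vector field on $D$. Suppose that
\[ \Delta\log f\geq\Div\beta-V,\qquad \|\beta\|_{L^2}\leq1,\qquad\|V\|_{L^1}\leq1. \]
Then $\|f\|_{L^2(D)}\leq\|f\|_{L^1(\partial D)}$.
\end{lemma}

\begin{proof}
Let $h$ be the harmonic function equal to $\log f$ on $\partial D$. Let $\psi$ and $\chi$ vanish on $\partial D$ and solve $\Delta\psi=\Div\beta$ and $\Delta\chi=-V$. Then $\|\nabla\psi\|_{L^2}\leq1$, and $f\leq e^{h+\psi+\chi}$ by the maximum principle.

Put $d\mu=e^{2h}ds\,dt$. Carleman's inequality \cite{Ca} states that
\begin{equation}\label{iso} 4\pi\mu(\Omega)\leq\Big(\int_{\partial\Omega}e^h\Big)^2 \end{equation}
for smooth Jordan domains $\Omega\subset D$. By filling in holes and summing over components, it holds for all smooth compact domains in $D$.

Let $\varphi$ be either $|\psi|$ or a Green function $G_\zeta(z)=\frac{1}{2\pi}\log\big|\frac{1-\bar\zeta z}{z-\zeta}\big|$. For $a>0$ put $m(a)=\mu\{\varphi>a\}$ and $e(a)=\int_{\{\varphi=a\}}|\nabla\varphi|$. For almost every $a$ with $m(a)>0$, the coarea formula, the Cauchy--Schwarz inequality and (\ref{iso}) give
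\[ -m'(a)\geq\int_{\{\varphi=a\}}\frac{e^{2h}}{|\nabla\varphi|}\geq\frac{4\pi m(a)}{e(a)}. \]
As $m$ is monotone, $m(a)\leq\mu(D)\exp\big(-4\pi\int_0^a e(b)^{-1}db\big)$. For $\varphi=G_\zeta$ we have $e\equiv1$, so $m(a)\leq\mu(D)e^{-4\pi a}$. For $\varphi=|\psi|$ we have $\int_0^\infty e(b)\,db\leq1$, so $m(a)\leq\mu(D)e^{-4\pi a^2}$ by Cauchy--Schwarz. Integrating,
\[ \int_De^{4G_\zeta}d\mu\leq2\mu(D),\qquad\int_De^{4|\psi|}d\mu\leq4\mu(D). \]
Since $\chi=\int_DG_\zeta V(\zeta)\,d\zeta$ and $\|V\|_{L^1}\leq 1$, Jensen's inequality gives $\int_De^{4\chi}d\mu\leq2\mu(D)$. Hence
\[ \int_Df^2\leq\int_De^{2\psi+2\chi}d\mu\leq\sqrt8\,\mu(D)\leq\Big(\int_{\partial D}f\Big)^2, \]
where the last step is (\ref{iso}) for $\Omega=D$.
\end{proof}

Write $\partial=\partial_s-i\partial_t$ and $\bar\partial=\partial_s+i\partial_t$, so that $\Delta=\bar\partial\partial$. On the complexification $v^*TQ\otimes\C$ put $\nabla'=\nabla_s-i\nabla_t$ and $\nabla''=\nabla_s+i\nabla_t$.

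\begin{lemma}\label{bochner}
Let $v$ be a filling and let $\Psi=v_s-iv_t$. Then $|\nabla''\Psi|\leq c|dv||dv^\xi|$. Moreover, for each $\nu>0$ there is a smooth vector field $\beta$ with $|\beta|\leq c|dv^\xi|$ and
\[ \Delta\log\big(|dv|^2+\nu\big)\geq\Div\beta-c|dv^\xi|^2. \]
The constant $c$ is independent of $v$ and $\nu$.
\end{lemma}

\begin{proof}
We have $\nabla_sv_t-\nabla_tv_s=T(v_s,v_t)$, and (\ref{veq}) gives $\nabla_sv_s+\nabla_tv_t=I\,T(v_s,v_t)^\xi$. These are, up to sign, the imaginary and real parts of $\Upsilon:=\nabla''\Psi$. So the first assertion follows from (\ref{torsion}).

Let $(\cdot,\cdot)$ be the Hermitian product, linear in the first argument. Put
\[ f=|\Psi|^2+\nu=|dv|^2+\nu,\qquad P=(\nabla'\Psi,\Psi),\qquad g=(\Upsilon,\Psi). \]
Then $\partial f=P+\bar g$ and $\bar\partial f=\bar P+g$. Let $R$ now denote the curvature of $TQ$, and put $K=\langle R(v_s,v_t)v_t,v_s\rangle$. We have $\nabla''\nabla'-\nabla'\nabla''=-2iR(v_s,v_t)$ and $(R(v_s,v_t)\Psi,\Psi)=-2iK$. Therefore
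\[ \bar\partial P=|\nabla'\Psi|^2+(\nabla'\Upsilon,\Psi)-4K=|\nabla'\Psi|^2+\partial g-|\Upsilon|^2-4K. \]
Substitute this into
\[ \Delta\log f=\bar\partial(\bar g/f)+\frac{\bar\partial P}{f}-\frac{P(\bar P+g)}{f^2} \]
and use $\partial g/f=\partial(g/f)+g(P+\bar g)/f^2$. The terms containing $gP$ cancel, leaving
\[ \Delta\log f=2\operatorname{Re}\partial(g/f)+\frac{|g|^2}{f^2}+\Big(\frac{|\nabla'\Psi|^2}{f}-\frac{|P|^2}{f^2}\Big)-\frac{|\Upsilon|^2+4K}{f}. \]
The first term is the divergence of $\beta=2g/f$, viewed as a planar vector field, and $|\beta|\leq c|dv^\xi|$. The next two terms are nonnegative. Finally $|\Upsilon|^2\leq cf|dv^\xi|^2$, and $K\leq cf|dv^\xi|^2$. Indeed, the contribution of $E$ to $K$ is bounded by (\ref{curv}), and the contribution of $\xi$ is $\langle R(v_s,v_t)v_t^\xi,v_s^\xi\rangle\leq c|dv|^2|dv^\xi|^2$.
\end{proof}

We can now prove the estimate on which the paper rests. Let $(r,\theta)$ be polar coordinates on $D$.

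\begin{theorem}\label{fill}
If $(Q,\sigma)$ is nonpositive, there is $\ep_1>0$ such that every filling $v$ with $\|dv^\xi\|_{L^2(D)}\leq\ep_1$ satisfies
\[ \|dv\|_{L^4(D)}\leq2\,\|v_\theta\|_{L^2(\partial D)}. \]
\end{theorem}

\begin{proof}
For small $\ep_1$, Lemma \ref{bochner} allows us to apply Lemma \ref{carleman} to $|dv|^2+\nu$. Letting $\nu\to0$ gives
\[ \|dv\|_{L^4(D)}^2\leq\int_{\partial D}\big(|v_r|^2+|v_\theta|^2\big)\,d\theta. \]
To remove $v_r$ we use the Hopf differential $\mathcal{H}=|v_s|^2-|v_t|^2-2i\langle v_s,v_t\rangle$. This is the complex bilinear square of $\Psi$, so $|\bar\partial\mathcal{H}|\leq c|dv|^2|dv^\xi|$. By Stokes' theorem,
\[ \int_{\partial D}\big(|v_r|^2-|v_\theta|^2\big)\,d\theta=\operatorname{Re}\int_{\partial D}z^2\mathcal{H}\,d\theta=\operatorname{Re}\int_Dz\,\bar\partial\mathcal{H}\,ds\,dt\leq c\,\ep_1\|dv\|_{L^4(D)}^2. \]
The theorem follows once $c\,\ep_1\leq\frac12$.
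\end{proof}

\begin{remark}
Some condition on the curvature is necessary. The complement of a small cap in a round two-sphere is a conformal harmonic disc with short boundary and large area. For this reason we will allow the filling to take values in a manifold other than $C$. When $C$ is Lagrangian, that manifold will be a point.
\end{remark}

\section{Attaching fillings to pseudoholomorphic discs}

Recall that $(M,\omega)$ is \emph{geometrically bounded} if it has an almost complex structure $J$ and a complete metric $g$, with sectional curvature bounded above and injectivity radius bounded below, such that $\omega(p,Jp)\geq c_1|p|_g^2$ and $|\omega(p,p')|\leq c_2|p|_g|p'|_g$ for positive constants $c_1,c_2$. Fix such a $J$. We measure lengths in $M$ using $|p|^2=\omega(p,Jp)$, which is uniformly equivalent to $g$. Two consequences of the monotonicity lemma \cite{Si} will be needed:
\begin{itemize}
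\item[(G1)] There is $\hbar>0$ such that every nonconstant $J$-holomorphic sphere has area at least $\hbar$.
\item[(G2)] For every compact $Z\subset M$ there is a compact $Z'\subset M$ containing every compact connected $J$-holomorphic curve of area at most $1$ whose boundary is nonempty and lies in $Z$.
\end{itemize}
Our sign conventions are $\omega(\cdot,X_F)=dF$ and $\{F,G\}=\omega(X_F,X_G)$.

\begin{dfn}\label{type}
A compact coisotropic submanifold $C\subset M$ without boundary is of \textbf{nonpositive type} if there are a nonpositive presymplectic manifold $(Q,\sigma)$ and a smooth map $q\co C\to Q$ such that $q^*\sigma=\omega|_C$ and $\sigma$ has the same rank as $\omega|_C$.
\end{dfn}

The main case is $Q=C$, with $q$ the identity. Throughout this section fix $C$, $q$, and data on $Q$ as in Section 1. If $\dim M=2n$ and $\sigma$ has rank $2m$, then $\dim C=n+m$. So for $x\in C$ the subspace
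\begin{equation}\label{lag}
\big\{\big(p,(dq(p))^\xi\big)\bigm| p\in T_xC\big\}\subset T_xM\oplus\xi_{q(x)}
\end{equation}
is Lagrangian for $\omega\oplus(-\sigma)$, and hence totally real for $J\oplus(-I)$.

A \emph{perturbation} is a one-form $\Theta=F\,ds+G\,dt$, where $F$ and $G$ are smooth compactly supported functions on $\operatorname{int}(D)\times M$. Put
\[ \mathcal{K}_\Theta=\partial_sG-\partial_tF+\{F,G\},\qquad\|\Theta\|=\int_D\max_M\mathcal{K}_\Theta(z,\cdot)\,ds\,dt. \]
A \emph{path} of perturbations is a smooth family $\{\Theta_\tau\}_{\tau\in[0,1]}$ with supports in a common compact set.

Let $\gr(q)\subset C\times Q$ be the graph of $q$. Let $\mathcal{B}$ be the Hilbert manifold of maps
\[ w=(u,v)\co(D,\partial D)\to(M\times Q,\gr(q)) \]
of class $W^{3,2}$ which are homotopic, as maps of pairs, to a constant. Let $\mathcal{M}(\Theta)$ consist of those $w\in\mathcal{B}$ for which $v$ solves (\ref{veq}) and
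\begin{equation}\label{ueq} u_s-X_F+J(u_t-X_G)=0. \end{equation}
The energy of such a pair is
\[ \En(w)=\int_D\big(|u_s-X_F|^2+|v_s^\xi|^2\big)\,ds\,dt. \]
The equations, $\En(w)$ and $\|\Theta\|$ do not depend on the conformal coordinate used to write them.

\begin{lemma}\label{energy}
Every $w\in\mathcal{M}(\Theta)$ satisfies $\En(w)=\int_D\mathcal{K}_\Theta(z,u(z))\,ds\,dt\leq\|\Theta\|$.
\end{lemma}

\begin{proof}
By the equations, $|v_s^\xi|^2=-\sigma(v_s,v_t)$ and
\[ |u_s-X_F|^2=\omega(u_s,u_t)-\partial_s\big(G(z,u)\big)+\partial_t\big(F(z,u)\big)+\mathcal{K}_\Theta(z,u). \]
The two middle terms integrate to zero. The closed form $\omega\oplus(-\sigma)$ vanishes on $\gr(q)$ and $w$ is homotopic to a constant, so $\int_D(u^*\omega-v^*\sigma)=0$.
\end{proof}

The next lemma is elliptic regularity for our system, which mixes first and second order equations. We write $D_\rho(z)$ for the set of points of $D$ at distance less than $\rho$ from $z$.

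\begin{lemma}\label{local}
Elements of $\mathcal{M}(\Theta)$ are smooth. Moreover, for each compact $Z\subset M$ there are constants $c_l$, independent of $\Theta$, with the following property. Let $w\in\mathcal{M}(\Theta)$, $z\in D$ and $0<\rho\leq1$. Suppose that $\Theta$ vanishes over $D_\rho(z)$, that $u(D_\rho(z))\subset Z$, and that
\[ \rho\int_{D_\rho(z)}|dw|^3\leq1. \]
Then $|\nabla^{l-1}dw(z)|\leq c_l\,\rho^{-l}$ for all $l\geq1$. If $D_\rho(z)$ misses $\partial D$, the same holds with $v$ in place of $w$ and no hypothesis on $u$ or $\Theta$.
\end{lemma}

\begin{proof}
After rescaling by $\rho$, Morrey's inequality bounds the H\"older norm of $w$. So we may shrink the domain by a fixed factor, rescale, and apply a M\"obius transformation near $\partial D$, to reach the following situation. The domain is the unit disc or half disc, $z$ is within $\frac12$ of the origin, $\|dw\|_{L^3}\leq c$, and $w$ takes values in one of finitely many charts. In the case of the half disc these charts are centered on $\gr(q)$. We treat this case. The other is the same without boundary conditions, and there $u$ may be omitted.

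Use coordinates $(a,b)$ on $Q$, with $a\in\R^{2m}$, in which $E=\ker da$. Then $y=(u,a\circ v)$ solves
\[ y_s+\mathcal{J}(w)y_t=0,\qquad\mathcal{J}=J\oplus(-I). \]
Its boundary values lie in $L=\{(x,a(q(x)))\mid x\in C\}$. On the boundary $w$ is a function of $y$, so there $\mathcal{J}(w)$ is given by a complex structure defined along $L$. By (\ref{lag}), $L$ is totally real for this structure. Choose coordinates for $y$ in which $L=\R^{n+m}$ and this structure is $i$. The linear theory \cite[Section B.4]{MS} then gives the following, for $p>2$ and $l\geq1$: a $W^{l,p}$ bound on $w$, and hence on the coefficient $\mathcal{J}(w)$, implies a $W^{l+1,p}$ bound on $y$ on any smaller half disc.

On the boundary $b\circ v=b(q(u))$, which is the restriction of a smooth function $f(y)$. So $\tilde b=b\circ v-f(y)$ vanishes there. The second equation of (\ref{veq}) takes the form
\[ \Delta\tilde b=\Gamma(w)\Delta y+\Gamma'(w)(dw,dw) \]
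with smooth coefficients $\Gamma,\Gamma'$. We now alternate the estimate for $y$ with the $L^p$ estimates for the Dirichlet problem, shrinking the domain each time. The $W^{1,3}$ bound on $w$ bounds $y$ in $W^{2,3}$ and $\Delta\tilde b$ in $L^{3/2}$. Hence it bounds $w$ in $W^{2,3/2}\subset W^{1,6}$. This bounds $\Delta\tilde b$ in $L^3$, and so $w$ in $W^{2,3}$. For $l\geq2$, a bound on $w$ in $W^{l,3}$ bounds $y$ in $W^{l+1,3}$ and $\Delta\tilde b$ in the algebra $W^{l-1,3}$, and therefore $w$ in $W^{l+1,3}$. This proves the estimates.

The same argument shows that $w$ is smooth near $\partial D$ and that $v$ is smooth in the interior. Interior smoothness of $u$ is standard.
\end{proof}

In the following proposition it is essential that the threshold does not depend on the derivatives of the perturbations.

\begin{prop}\label{compact}
There is $\ep_2>0$ such that, for every path of perturbations with $\|\Theta_\tau\|\leq\ep_2$ for all $\tau$, the set $\{(\tau,w)\mid w\in\mathcal{M}(\Theta_\tau)\}$ is compact in $[0,1]\times\mathcal{B}$.
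\end{prop}

\begin{proof}
Take $\ep_2<\min\{1,\hbar,\ep_1^2/2\}$. We write $c_\Theta$ for constants that may depend on the path, while $c$ may not. Choose $0<\eta<\frac1{10}$ so that all $\Theta_\tau$ vanish over $A_8$, where $A_j=\{1-j\eta\leq|z|\leq1\}$. Let $w=(u,v)\in\mathcal{M}(\Theta_\tau)$, so that $\En(w)\leq\ep_2$.

\emph{Step 1: interior bounds on $u$.} Outside a compact subset of $M$ containing $C$ and the supports of the perturbations, $u$ is $J$-holomorphic and has area at most $1$. By (G2), its image lies in a compact set depending only on the path. If $|du|$ were not uniformly bounded on some compact subset of $\operatorname{int}(D)$, the usual rescaling argument \cite[Section 4.2]{MS} would give a nonconstant $J$-holomorphic sphere of area at most $\ep_2$, contrary to (G1). So all derivatives of $u$ are uniformly bounded on compact subsets of $\operatorname{int}(D)$. In particular $|du|\leq c_\Theta$ on $D\setminus A_1$.

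\emph{Step 2: $u(A_3)$ lies in a compact set $Z$ independent of the path.} Let $\zeta\in\partial D$, and let $\ell(r)$ be the length of the image under $u$ of the arc $\{z\in D\mid|z-\zeta|=r\}$. By Cauchy--Schwarz,
\[ \int_{4\eta}^{8\eta}\frac{\ell(r)^2}{\pi r}\,dr\leq\int_{A_8}|du|^2\leq2. \]
So $\ell(r)\leq4$ for some $r\in[4\eta,8\eta]$. Then $u|_{D_r(\zeta)}$ is a $J$-holomorphic curve of area at most $1$ whose boundary is within distance $4$ of $C$, and (G2) applies.

\emph{Step 3: second derivatives near the boundary.} Put $X=\|dw\|_{L^4(D)}$. Let $\mathsf{M}$ be the Hardy--Littlewood maximal function of $|dw|^3$, extended by zero outside $D$. For $z\in A_2$, let $\rho$ be the largest number in $(0,\eta]$ with $\rho\int_{D_\rho(z)}|dw|^3\leq1$. Either $\rho=\eta$, or equality holds and $\rho^{-3}\leq\pi\mathsf{M}(z)$. By Step 2 and Lemma \ref{local},
\[ |\nabla du(z)|\leq c\,\mathsf{M}(z)^{2/3}+c\,\eta^{-2}. \]
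The maximal operator is bounded on $L^{4/3}$, so
\begin{equation}\label{second} \|\nabla du\|_{L^2(A_2)}\leq cX^2+c_\Theta. \end{equation}

\emph{Step 4: a bound on $X$.} Let $f=\chi|du|$, where $\chi\co D\to[0,1]$ is a smooth function supported in $A_2$ and equal to $1$ on $A_1$. Then $\|f\|_{L^2}\leq\sqrt{2\ep_2}$, and $\|f\|_{W^{1,2}}\leq cX^2+c_\Theta$ by (\ref{second}). The Ladyzhenskaya and trace inequalities on $D$ give
\[ \|f\|_{L^4(D)}^2+\|f\|_{L^2(\partial D)}^2\leq c\,\|f\|_{L^2}\|f\|_{W^{1,2}}\leq c\sqrt{\ep_2}\,X^2+c_\Theta. \]
By Step 1, $\|du\|_{L^4(D)}^2\leq\|f\|^2_{L^4(D)}+c_\Theta$. Since $\|dv^\xi\|_{L^2}^2\leq2\ep_2\leq\ep_1^2$ and $v=q\circ u$ on $\partial D$, Theorem \ref{fill} gives $\|dv\|^2_{L^4(D)}\leq c\|f\|^2_{L^2(\partial D)}$. Altogether,
\[ X^2\leq c\sqrt{\ep_2}\,X^2+c_\Theta. \]
As $c$ is independent of the path, we may fix $\ep_2$ so that $c\sqrt{\ep_2}\leq\frac12$. Then $X\leq c_\Theta$.

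By H\"older's inequality, the integral hypothesis of Lemma \ref{local} now holds for a radius depending only on the path. That lemma and Step 1 bound all derivatives of $w$ on $D$, and compactness follows from the Arzel\`a--Ascoli theorem.
\end{proof}

We next produce solutions by the degree argument of Gromov \cite{Gr}, which was applied to displacement energy by Oh \cite{Oh}. Fix a smooth compactly supported map $\iota\co M\to\R^N$ such that
\begin{equation}\label{iota} |\iota(y)-\iota(x)|\geq\min\{d(x,y),1\}\qquad(x\in C,\ y\in M). \end{equation}
One can take a large multiple of $(\chi\iota_0,\chi)$, where $\iota_0$ embeds $M$ in a Euclidean space and $\chi$ is a cutoff function equal to $1$ near $C$. Note that $\iota$ embeds $C$.

From now on we identify $D\setminus\{\pm1\}$ conformally with the strip $\R\times[0,1]$, and $(s,t)$ denote the coordinates on the strip. Let $P_0=[0,1]\times[0,\frac18]$, and let $\bar u\in\R^N$ be the mean of $\iota\circ u$ over $P_0$.

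\begin{prop}\label{exist}
There is $\ep_3>0$ with the following property. Let $\{\Theta_\tau\}$ be a path of perturbations vanishing over $P_0$, with $\Theta_0=0$ and $\|\Theta_\tau\|\leq\ep_3$ for all $\tau$. Then for every $x\in C$ there is $w=(u,v)\in\mathcal{M}(\Theta_1)$ such that
\[ |\bar u-\iota(x)|\leq c\sqrt{\En(w)}. \]
\end{prop}

\begin{proof}
Let $w\in\mathcal{M}(\Theta_\tau)$. We have $\|du\|^2_{L^2(P_0)}\leq2\En(w)$, and $u$ maps the bottom edge of $P_0$ into $C$. By the Poincar\'e and trace inequalities, $\bar u$ is within distance $c\sqrt{\En(w)}$ of $\iota(C)$. Take $\ep_3\leq\ep_2$ so small that this forces $\bar u$ into a tubular neighborhood of $\iota(C)$. The nearest point projection of $\bar u$ then defines a smooth map $\ev\co\mathcal{O}\to C$ on an open set $\mathcal{O}\subset\mathcal{B}$ containing every $\mathcal{M}(\Theta_\tau)$. It suffices to show that $\ev(\mathcal{M}(\Theta_1))=C$.

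The left sides of (\ref{ueq}) and (\ref{veq}), written in the coordinate of the disc, form a smooth section of the Hilbert bundle over $\mathcal{B}$ with fiber
\[ W^{2,2}(u^*TM)\oplus W^{2,2}(v^*\xi)\oplus W^{1,2}(v^*E). \]
A tangent vector to $\mathcal{B}$ is a $W^{3,2}$ section $(\hat u,\hat a,\hat b)$ of $u^*TM\oplus v^*\xi\oplus v^*E$ such that $\hat u\in TC$ and $\hat a+\hat b=dq(\hat u)$ along $\partial D$. Up to terms of lower order, which are compact, the linearization at a zero is
\[ (\hat u,\hat a,\hat b)\mapsto\big(\mathcal{D}(\hat u,\hat a),\,-\nabla^*\nabla\hat b\big). \]
Here $\mathcal{D}$ is a Cauchy--Riemann operator for $J\oplus(-I)$ with the totally real boundary condition (\ref{lag}). Its Maslov index is zero because $w$ is homotopic to a constant, so its Fredholm index is $n+m=\dim C$ \cite[Theorem C.1.10]{MS}. On the subspace $\hat u=\hat a=0$, the second component is the Laplacian with Dirichlet boundary conditions, which is an isomorphism. Thus the linearization is Fredholm of index $\dim C$.

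If $w\in\mathcal{M}(0)$ then $\En(w)=0$. So $u$ is constant and $dv^\xi=0$, and then $v$ is constant by Theorem \ref{fill}. At a constant map the lower order terms vanish and $\mathcal{D}$ is surjective. Hence $\mathcal{M}(0)$ is cut out transversally, and $\ev\co\mathcal{M}(0)\to C$ is a diffeomorphism.

Suppose that $x\notin\ev(\mathcal{M}(\Theta_1))$. The conditions $w\in\mathcal{M}(\Theta_\tau)$ and $\ev(w)=x$ form a Fredholm problem of index one on $[0,1]\times\mathcal{O}$. By Proposition \ref{compact} its solution set is compact. This set misses $\tau=1$, and meets $\tau=0$ in a single regular point. Choose finitely many sections, vanishing near $\tau=0$ and $\tau=1$, that span the cokernels along the solution set, and add a small generic linear combination of them to the equations. Since Fredholm maps are locally proper, Sard's theorem shows that the new solutions near the old ones form a compact one-manifold with exactly one boundary point. This is impossible.
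\end{proof}

\section{Energy-capacity inequalities}

For a smooth compactly supported $H\co[0,1]\times M\to\R$, let $H_t=H(t,\cdot)$, let $\phi_H^t$ be the flow of $H$, and put $\|H\|=\int_0^1\osc_MH_t\,dt$, where $\osc$ denotes maximum minus minimum. Thus $\|\phi\|$ is the infimum of $\|H\|$ over all $H$ with $\phi_H^1=\phi$. Let $B_r(x)$ denote an open metric ball in $M$.

Part (ii) of our main theorem is proved by playing a bump function at $x$ against the disjoining Hamiltonian, as in the spectral invariant proofs of energy-capacity inequalities such as \cite{HLS}.

\begin{theorem}\label{main}
Let $C$ be a coisotropic submanifold of nonpositive type in a geometrically bounded symplectic manifold $(M,\omega)$. There is $c_0>0$ such that the following hold for all $\phi\in Ham(M,\omega)$.
\begin{itemize}
\item[(i)] If $\phi(C)\cap C=\varnothing$, then $\|\phi\|\geq c_0$.
\item[(ii)] If $\phi(B_r(x))\cap C=\varnothing$ for some $x\in C$ and $0<r\leq1$, then $\|\phi\|\geq c_0r^2$.
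\end{itemize}
\end{theorem}

\begin{proof}
Let $\phi=\phi_H^1$. Reparametrizing time does not change $\|H\|$, so we may assume that $H_t=0$ for $t\notin[\frac12,\frac34]$. For $S\geq1$ let $\kappa\co\R\to[0,1]$ be a smooth function that increases from $0$ to $1$ on $[-1,0]$, equals $1$ on $[0,S]$, decreases to $0$ on $[S,S+1]$, and vanishes elsewhere. The perturbation $\Theta'=\kappa(s)H_t\,dt$ has $\mathcal{K}_{\Theta'}=\kappa'(s)H_t$. Hence $\|\tau\Theta'\|=\tau\|H\|$ for $\tau\geq0$.

(i) Suppose that $\|H\|\leq\ep_3$. Proposition \ref{exist}, applied to the path $\tau\Theta'$, gives $(u,v)\in\mathcal{M}(\Theta')$ of energy at most $\ep_3$. For some $s\in[0,S]$ we then have
\[ \int_0^1|u_t(s,t)-X_{H_t}|^2\,dt\leq\ep_3/S. \]
The path $t\mapsto(\phi_H^t)^{-1}(u(s,t))$ joins $C$ to $\phi^{-1}(C)$. Its length is at most $S^{-1/2}$ times a constant depending only on $H$. Since $S$ is arbitrary, $C$ meets $\phi^{-1}(C)$. So (i) holds for any $c_0\leq\ep_3$.

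(ii) Let $c_0\leq\min\{1,\ep_3/5\}$ be a constant to be determined, and suppose that $\|H\|<c_0r^2$. Take $S=1$ and put $h=4c_0r^2$. In what follows, constants $c$ are independent of $c_0$, $x$, $r$ and $H$.

Fix a smooth function $\chi\co[0,\infty)\to[0,1]$ equal to $1$ near $0$ and to $0$ on $[\frac12,\infty)$. Define
\[ f(y)=\chi\big(|\iota(y)-\iota(x)|/r\big),\qquad f^t=f\circ(\phi_H^t)^{-1}. \]
By (\ref{iota}), $f$ has compact support in $B_r(x)$. Also
\begin{equation}\label{bump} |X_f|\leq c/r,\qquad1-f(y)\leq c\,|\iota(y)-\iota(x)|/r. \end{equation}
We have $f^t=f$ for $t\leq\frac12$, $f^t=f^1$ for $t\geq\frac34$, and $\partial_tf^t=\{f^t,H_t\}$. The hypothesis on $\phi$ implies that $f^1$ vanishes on $C$.

Fix a smooth function $\gamma\geq0$ on $\R$, supported in $[0,1]$, with integral $1$. Let $\lambda\co[0,1]\to[0,1]$ be a smooth function that increases from $0$ to $1$ in a fixed way on $[\frac18,\frac14]$, equals $1$ on $[\frac14,1-2\eta]$, decreases to $0$ on $[1-2\eta,1-\eta]$, and vanishes elsewhere. Here $\eta\in(0,\frac18)$ is chosen, depending on $H$, so that
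\begin{equation}\label{eta} \sup|df^1|\cdot\|\gamma\|_{L^2}\cdot\sqrt{2\eta\,\ep_3}\leq\tfrac14. \end{equation}
Consider the perturbation
\[ \Theta=h\,\gamma(s)\lambda(t)f^t\,ds+\kappa(s)H_t\,dt. \]
Since $\kappa=1$ on the support of $\gamma$, the Poisson bracket cancels the term containing $\partial_tf^t$, and
\[ \mathcal{K}_\Theta=\kappa'(s)H_t-h\,\gamma(s)\lambda'(t)f^t. \]
Join $0$ to $\Theta'$ through the multiples $\tau\Theta'$, and then $\Theta'$ to $\Theta$ by increasing the coefficient of $ds$ from $0$. After reparametrization this is a path of perturbations vanishing over $P_0$, along which $\|\Theta_\tau\|\leq\|H\|+h\leq5c_0r^2\leq\ep_3$. Proposition \ref{exist} gives $w=(u,v)\in\mathcal{M}(\Theta)$ with
\[ \En(w)\leq5c_0r^2,\qquad|\bar u-\iota(x)|\leq c\sqrt{c_0}\,r. \]
Put $P=[0,1]\times[0,\frac14]$ and $P'=[0,1]\times[1-2\eta,1]$. By Lemma \ref{energy},
\begin{equation}\label{final} 0\leq\En(w)\leq\|H\|-h\int_P\gamma\lambda'f(u)+h\int_{P'}\gamma|\lambda'|f^1(u). \end{equation}

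On $P$ we have $H_t=0$ and $f^t=f$. So (\ref{bump}) gives
\[ \|du\|_{L^2(P)}\leq c\sqrt{\En(w)}+ch/r\leq c\sqrt{c_0}\,r. \]
The Poincar\'e inequality now yields $\|\iota\circ u-\iota(x)\|_{L^2(P)}\leq c\sqrt{c_0}\,r$. Since $\int_P\gamma\lambda'=1$, the second estimate of (\ref{bump}) shows that
\[ \int_P\gamma\lambda'f(u)\geq1-c\sqrt{c_0}. \]
We fix $c_0$ so that the right side is at least $\frac34$.

On $P'$ we again have $H_t=0$, so $\|u_t\|^2_{L^2(P')}\leq\En(w)\leq\ep_3$ by (\ref{ueq}). As $f^1(u(s,1))=0$, for $(s,t)\in P'$ we have
\[ f^1(u(s,t))\leq\sup|df^1|\cdot\sqrt{2\eta}\,\|u_t(s,\cdot)\|_{L^2([1-2\eta,1])}. \]
Together with (\ref{eta}) this gives $\int_{P'}\gamma|\lambda'|f^1(u)\leq\frac14$.

Thus (\ref{final}) reads $0\leq\frac h4-\frac{3h}4+\frac h4$, a contradiction.
\end{proof}

\begin{cor}\label{nondeg}
Under the hypotheses of Theorem \ref{main}, $C$ has positive displacement energy and $\delta$ is nondegenerate on $\mathcal{L}(C)$. More precisely, every $C'\in\mathcal{L}(C)$ satisfies
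\[ \delta(C,C')\geq c_0\min\Big\{1,\ \max_{x\in C}d(x,C')^2\Big\}. \]
\end{cor}

\begin{proof}
The first assertion is Theorem \ref{main}(i). If $\phi(C')=C$ and $B_r(x)$ misses $C'$, then $\phi(B_r(x))$ misses $C$. So the inequality follows from Theorem \ref{main}(ii). Its right side vanishes only if $C\subset C'$. As $C$ and $C'$ are diffeomorphic compact manifolds without boundary, this forces $C=C'$. Nondegeneracy follows because $\delta$ is invariant under $Ham(M,\omega)$.
\end{proof}

\begin{remark}
In the language of \cite{U14} and \cite{U15}, the rigid locus of $C$ is all of $C$. By \cite[Theorem 1.3]{U15}, the bound of Corollary \ref{nondeg} also holds for $\int_0^1\osc_CH_t\,dt$ whenever $\phi_H^1(C)=C'$.
\end{remark}

We also obtain an affirmative answer, for our class of submanifolds, to Ginzburg's question about the coisotropic Liouville class \cite[Question 1.6]{Gi}. The stable case is treated in \cite{Bo} and \cite{Gi}.

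\begin{cor}
Suppose in addition that $\omega=d\lambda$, that the Liouville vector field of $\lambda$ is complete, and that $C$ is displaceable. Then there is no $f\in C^\infty(C)$ with $\lambda=df$ on $TC^\omega$.
\end{cor}

\begin{proof}
Otherwise extend $f$ to a compactly supported function on $M$. The Liouville vector field of $\lambda-df$ is complete, and is tangent to $C$ because $\lambda-df$ vanishes on $TC^\omega$. Its flow $\psi_t$ preserves $C$ and satisfies $\psi_t^*\omega=e^t\omega$. If $\phi$ displaces $C$ then so does $\psi_t\phi\psi_t^{-1}$, whose Hofer norm is $e^t\|\phi\|$. For $t\to-\infty$ this contradicts Theorem \ref{main}(i).
\end{proof}

\subsection{Submanifolds of nonpositive type}

It remains to verify the hypothesis of Theorem \ref{main} in the cases announced at the outset.

\begin{prop}\label{examples}
A presymplectic manifold $(Q,\sigma)$ is nonpositive in each of the following cases.
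\begin{itemize}
\item[(i)] $E$ has rank at most one, or is framed by commuting vector fields.
\item[(ii)] $E$ has a smooth metric for which all leaves have negative sectional curvature.
\item[(iii)] $Q$ has a Riemannian metric for which the leaves are totally geodesic and have nonpositive sectional curvature.
\item[(iv)] $Q$ is a complex manifold, $E$ is a holomorphic line subbundle of $TQ$, and $E^*$ has a Hermitian metric of semipositive curvature.
\end{itemize}
Products of nonpositive presymplectic manifolds are nonpositive.
\end{prop}

\begin{proof}
Given $p_1,p_2$, put $x_j=p_j^E$, $A^2=|p_1|^2+|p_2|^2$ and $B^2=|p_1^\xi|^2+|p_2^\xi|^2$. Let $K$ denote the left side of (\ref{curv}). We must show that $K\leq cA^2B^2$. For products this follows by adding the inequalities for the factors.

(i) A metric connection on a bundle of rank at most one is flat, and is torsion free along the leaves. A commuting frame can be declared orthonormal and parallel, which gives a flat connection that is torsion free along the leaves. In both cases $K=0$.

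(ii) Choose any complement $\xi$, and extend the leafwise Levi-Civita connection to a metric connection on $E$. By compactness the leaves have curvature at most $-k$ for some $k>0$. Since $R$ takes values in skew endomorphisms,
\[ K\leq-k|x_1\wedge x_2|^2+cAB\,|x_1\wedge x_2|\leq\frac{c^2}{4k}A^2B^2. \]

(iii) Extend the leafwise Levi-Civita connection by setting $\nabla_YX=[Y,X]^E$ for sections $Y$ of $\xi$ and $X$ of $E$. Locally $\xi$ is spanned by sections $Y$ whose flows preserve the foliation. Because the leaves are totally geodesic, these flows are isometries between leaves, and so preserve the leafwise Levi-Civita connections. Hence $\nabla$ is metric and $R(Y,X)=0$. It follows that
\[ K=\langle R(x_1,x_2)x_2,x_1\rangle+\langle R(p_1^\xi,p_2^\xi)x_2,x_1\rangle\leq cA^2B^2. \]

(iv) Give $E$ the dual metric and its Chern connection, which restricts to the Levi-Civita connection of each leaf. Let $j$ be the complex structure. Then $R=\varpi\otimes j$ for a semipositive real $(1,1)$-form $\varpi$. Put $a=\langle jx_1,x_2\rangle$, so that $K=-\varpi(p_1,p_2)\,a$. We have $\varpi(x_1,x_2)=ka$, where $-k\leq0$ is the curvature of the leaf at the point in question. The Cauchy--Schwarz inequality for the semidefinite form $\varpi(\cdot,j\cdot)$ gives $|\varpi(x,p)|\leq c\sqrt k\,|x||p|$ for $x\in E$ and $p\in TQ$. Therefore
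\[ K\leq-ka^2+c\sqrt k\,|a|AB+cA^2B^2, \]
and completing the square in $\sqrt k\,|a|$ finishes the proof.
\end{proof}

\begin{cor}\label{list}
The following compact coisotropic submanifolds are of nonpositive type. So in a geometrically bounded symplectic manifold they have positive displacement energy, and $\delta$ is nondegenerate on their orbits.
\begin{itemize}
\item[(i)] Stable coisotropic submanifolds.
\item[(ii)] Regular level sets of maps $(f_1,\dots,f_k)\co M\to\R^k$ with $\{f_i,f_j\}=0$.
\item[(iii)] Those whose characteristic foliation is as in Proposition \ref{examples}(ii) or (iii).
\item[(iv)] Hypersurfaces, Lagrangian submanifolds, and regular coisotropic submanifolds.
\item[(v)] Products of any of these.
\end{itemize}
\end{cor}

\begin{proof}
For Lagrangian and regular submanifolds, let $q$ be the projection to the leaf space, on which $E=0$. In the other cases of (i)--(iv) take $Q=C$ and apply Proposition \ref{examples}. In (i), the frame $Y_1,\dots,Y_k$ of $TC^\omega$ dual to the forms $\alpha_l$ commutes, since $\alpha_l([Y_i,Y_j])=-d\alpha_l(Y_i,Y_j)=0$. In (ii) the fields $X_{f_i}$ are a commuting frame. For (v), take the product of the maps $q$.
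\end{proof}

When $C$ is orientable and has codimension two, a Riemannian metric makes each leaf a Riemann surface. A leaf is called \emph{parabolic} if its universal cover is conformally $\C$, and \emph{hyperbolic} if its universal cover is conformally the disc.

\begin{cor}\label{two}
Let $C$ be a compact connected orientable coisotropic submanifold of codimension two, with no parabolic leaf, in a geometrically bounded symplectic manifold. Then $C$ has positive displacement energy and $\delta$ is nondegenerate on $\mathcal{L}(C)$.
\end{cor}

\begin{proof}
Let $\Sigma\subset C$ be the union of the leaves that are spheres. By Reeb stability, each such leaf has a compact neighborhood which is a union of spherical leaves. So $\Sigma$ is open.

To see that $\Sigma$ is closed, let $x_j\to x$, where $x_j$ lies on a spherical leaf $L_j$. Brody's reparametrization lemma gives holomorphic maps $g_j\co\{|z|<j\}\to L_j$ with $|dg_j(0)|=1$ and with locally uniformly bounded derivatives. A subsequence converges to a nonconstant holomorphic map from $\C$ to a leaf $L$. Then $L$ is not hyperbolic, so it is a sphere. Infinitely many $L_j$ therefore lie in the compact neighborhood of $L$ described above, and $x\in\Sigma$.

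If $\Sigma=C$, then $C$ is regular by Reeb stability. Otherwise every leaf is hyperbolic. By a theorem of Ghys (see \cite[Theorem B]{AY}), a foliation of a compact manifold by hyperbolic surfaces admits a smooth metric for which all leaves are negatively curved. In either case Corollary \ref{list} applies.
\end{proof}

\begin{cor}\label{divisor}
Let $M$ be a compact complex manifold with a holomorphic symplectic form $\Omega$, and let $\omega=\operatorname{Re}\Omega$. Let $C\subset M$ be a smooth divisor whose normal bundle has a Hermitian metric of semipositive curvature, for instance a smooth member of a base point free linear system. Then $\delta$ is nondegenerate on $\mathcal{L}(C)$.
\end{cor}

\begin{proof}
Since $TC$ is a complex hyperplane, $TC^\omega=TC^\Omega$. This is a holomorphic line subbundle of $TC$, which $\Omega$ identifies with the dual of the normal bundle. So $C$ is coisotropic and Proposition \ref{examples}(iv) applies.
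\end{proof}

If $C$ is ample and $\dim_\C M\geq4$, then $C$ is not stable, because $TC^\omega$ is a nontrivial bundle, and it is not regular, by \cite{HV}.

\begin{remark}
Nonpositivity of $Q$ entered only through Theorem \ref{fill}, so our results hold whenever the conclusion of that theorem does, with any constant in place of $2$. I do not know whether nonpositive curvature of the leaves is enough by itself, without the control on the mixed curvature in (\ref{curv}). In codimension two, the argument leaves open the case of a foliation that has a parabolic leaf and is not of nonpositive type.
\end{remark}

\end{document}
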